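# The Boltzmann–Grad limit of weakly perturbed hard spheres, for all time

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Boltzmann's equation is meant to describe a dilute gas of colliding spheres, whatever its initial profile and however long it is observed. Derivations from the motion of the spheres have two limitations. They require the spheres to be nearly independent at the outset, and they last only while the equation has a regular solution. For general data of finite energy and entropy, the global solutions are the renormalized solutions of DiPerna and Lions [7]. We derive these from spheres that collide elastically whenever they touch and that are exposed to a vanishing noise. We also determine exactly how weak the noise may be.

The gas consists of $N$ spheres of diameter $\varepsilon$ in the unit torus $\mathbb T^d$, $d\ge2$, with
$$N\varepsilon^{d-1}=1,$$
so that a typical sphere collides at a rate of order one. Each velocity receives independent random kicks of variance $\sigma$ per unit time. Between two collisions, the kicks displace a sphere by about $\sqrt\sigma$. We ask only that this displacement be large compared with the diameter.

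The limiting equation, for a density on $\mathcal Z=\mathbb T^d\times\mathbb R^d$, is
$$\partial_tf+v\cdot\nabla_xf=Q^+(f,f)-f\,\nu[f].\tag{1.1}$$
The gain term and the collision frequency are
$$Q^+(f,g)=\iint f(x,v')g(x,v_*')\,B\,dv_*d\omega,\qquad \nu[f]=\iint f(x,v_*)\,B\,dv_*d\omega,\tag{1.2}$$
where $\omega\in S^{d-1}$, $B=((v-v_*)\cdot\omega)_+$, and
$$v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\omega.\tag{1.3}$$

Write $g^\sharp_t(x,v)=g_t(x+tv,v)$. A *solution* of (1.1) is a nonnegative $f\in C([0,\infty);L^1(\mathcal Z))$ such that:

- $\int f_t(1+|v|^2+|\log f_t|)$ is locally bounded in $t$;
- for almost every $z$, both $Q^+(f,f)^\sharp$ and $(f\nu[f])^\sharp$ are locally integrable in time;
- for every $t$, almost everywhere,
$$f_t^\sharp=f_0+\int_0^t\big(Q^+(f,f)-f\nu[f]\big)^\sharp_r\,dr.\tag{1.4}$$

Such an $f$ is a renormalized solution in the sense of [7]. This follows by applying the chain rule to $\log(1+f^\sharp)$ and using the local integrability of $\nu[f]$.

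We turn to the microscopic model. A configuration is $Z=(X,V)=(z_1,\dots,z_N)$, where $z_i=(x_i,v_i)$ and the centres are more than $\varepsilon$ apart. Spheres move in straight lines. When $x_j-x_i=\varepsilon\omega$ and $(v_i-v_j)\cdot\omega>0$, the two velocities change according to (1.3). At each of the times $\theta,2\theta,\dots$, every velocity receives an independent centred Gaussian increment with covariance $\sigma\theta\,\mathrm{Id}$. The parameters $\sigma$ and $\theta$ depend on $N$.

By Alexander's theorem [1] (see also [8]), the hard-sphere flow is defined for all positive and negative times outside a null set, and it preserves Lebesgue measure. Its collisions are binary and non-grazing, occur at distinct times, and are locally finite in number. Our process is therefore well defined when $Z(0)$ has a density $F_N$. We assume that
$$\int F_N\log F_N\le CN,\qquad \int |V|^2F_N\le CN.\tag{1.5}$$
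No independence or symmetry is assumed. Let $\mathcal P_N$ be the law of the empirical measure
$$\mu^N_t=\frac1N\sum_i\delta_{z_i(t)}$$
on the Skorokhod space of paths of probability measures on $\mathcal Z$.

**Theorem 1.1.** *Let $d\ge2$. Assume (1.5) and*
$$\theta\to0,\qquad\sigma\to0,\qquad\sigma/\varepsilon^2\to\infty.\tag{1.6}$$
*Then $\{\mathcal P_N\}$ is tight. Under every limit point, the path is almost surely of the form $f_t(z)\,dz$, where $f$ solves (1.1) on $[0,\infty)$.*

The statement is subsequential because we have no uniqueness theorem in this class. When a sufficiently regular solution exists, the whole sequence converges to it.

**Corollary 1.2.** *Assume (1.5) and (1.6). Let $g$ solve (1.1) on $[0,T]$, with $\int(1+|v|)^3g\,dv$ bounded in $(t,x)$. If $\mu_0^N\to g_0\,dz$ and $\int|v|^2d\mu_0^N\to\int|v|^2g_0$ in probability, then $\mu^N_t\to g_t\,dz$ in probability, uniformly on $[0,T]$.*

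The last condition in (1.6) cannot be weakened.

**Theorem 1.3.** *Suppose that $\sigma=O(\varepsilon^2)$. There are densities $F_N$ satisfying (1.5) such that $\{\mathcal P_N\}$ is tight and, under every limit point, the path is almost surely not a solution of (1.1).*

**Remarks.**

- In dimension three the threshold is $N\sigma\to\infty$. The noise supplies energy to the whole gas at rate $3N\sigma/2$. This may diverge as slowly as we please, while the gas itself has energy of order $N$.
- The period $\theta$ may tend to zero at any speed. The kicks may be very sparse, or an arbitrarily fine discretization of white noise.
- Condition (1.5) holds for $f_0^{\otimes N}$ conditioned on the absence of overlaps, if $f_0$ has finite energy and both $f_0$ and $\int f_0\,dv$ are bounded. The condition is preserved by the Newtonian flow and by reversing the velocities. Theorem 1.1 therefore applies even to the states in Loschmidt's reversibility objection.
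- We do not treat the noiseless gas with independent initial data beyond the lifespan of a regular solution. Nor do we prove the entropy dissipation inequality for the limit.

We close the introduction with an account of earlier work. Lanford [12] derived (1.1) from Newtonian hard spheres for a short time; see also [8]. Illner and Pulvirenti [11] treated a small cloud in vacuum for all time. Deng, Hani and Ma [5, 6] reached every interval on which a regular solution with Gaussian tails exists, and fluctuations on such intervals are studied in [15]. These results start from nearly independent particles. Reversibility makes some such restriction necessary, as is discussed in [3].

The closest precedent for Theorem 1.1 is due to Rezakhanlou [16]. He obtained DiPerna–Lions solutions from a model in which particles pass through one another and only a vanishing fraction of encounters, chosen at random, produce a collision. Here the collision rule is Newton's. The device of adding a noise that disappears from the limiting equation was used by Olla, Varadhan and Yau [14] for the Euler equations.

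Our plan comes from Hammond and Rezakhanlou's derivation of Smoluchowski's equation from coagulating Brownian particles [10]. We also borrow the following tools:

- The dynamical clusters of Lemma 3.1 go back to Sinai [17], and their parametrization by collision data is used in [4].
- Lemma 3.3 adapts the ideas of cut-norm sampling [2] and decoupling [18].
- Lemma 3.5 uses velocity averaging [9].
- The uniqueness argument for Corollary 1.2 is in the spirit of Lions [13].

We prove each of these in the form needed.

## 2. An outline of the proof

The main task is the Stosszahlansatz: collisions should occur at the rate predicted by a product of one-particle densities. In [10] it is proved directly for the empirical measure, in time-integrated form. One sums, over all pairs, a function that is up to sign the probability that the pair would react if left alone. The noise spreads this function over distances much larger than the range of interaction. The singular count of reactions can thus be exchanged for a regular sum over pairs, with errors caused by third particles.

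We use the corresponding sum. Fix a short time window $(p,p+\tau]$. Let $k(z,z')/N$ be the probability that two spheres, started from $z$ and $z'$ and subject only to their kicks, meet in this window. The number of collisions per particle should be close to
$$\frac1{N^2}\sum_{i\ne j}k(z_i(p),z_j(p)).\tag{2.1}$$
Three difficulties arise.

First, the noise spreads $k$ only over a distance $\sqrt\sigma$, so (2.1) is not a continuous function of the empirical measure. However, $\sup k=o(N)$ when $\sigma\gg\varepsilon^2$. We show that this bound, velocity averaging and Liouville's theorem allow $k$ to be replaced by a macroscopic kernel.

Second, we have no bounds on correlation functions with which to control third particles. Suppose that $i$ and $j$ are due to meet, but $i$ is deflected first. Then $i$ is also deflected in the system from which $j$ has been deleted, and that system is independent of the kicks of $j$. This observation replaces the three-particle estimates of [10]. Section 3 combines these arguments to prove the Stosszahlansatz for particles that have been flying freely since a given time.

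Third, we cannot bound the total number of collisions, and $Q^+(f,f)$ need not be integrable. To obtain (1.4), it is enough to understand a particle's first collision after a given time and its last collision before a given time. Section 4 shows that, in both cases, the two partners have usually been flying freely for a while. For the last collision this uses the dynamics run backwards.

Section 5 derives the equation. Section 6 proves Corollary 1.2 and Theorem 1.3.

## 3. Proving the Stosszahlansatz

### 3.1. Conventions

Fix an integer $T$; all times lie in $[0,T]$. We write "w.h.p." for "with probability tending to one as $N\to\infty$". Let $W_i(t)$ be the sum of the kicks of particle $i$ up to and including time $t$. Let $\mathcal F_t$ be generated by $Z(0)$ and all kicks up to that time. Sections 3.1–3.3 and 4 use only the condition $\sigma\to0$ from (1.6).

Since $F\log(1/F)\le e^{-\pi|V|^2}+\pi|V|^2F$, condition (1.5) gives $\mathbb E(\log F_N(Z(0)))_+\le CN$. After conditioning $Z(0)$ on an event of probability at least $1-C/A$, we have
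$$F_N\le e^{AN},\qquad |V(0)|^2\le AN.\tag{3.1}$$
The conditioning changes $\mathcal P_N$ by at most $C/A$ in total variation, and this bound passes to limit points. As $A$ is arbitrary, we may assume (3.1). Constants may now depend on $A$, $T$ and $d$.

Collisions preserve $|V|$, and the kicks are isotropic in $\mathbb R^{dN}$. Hence
$$(|V(t)|)_{t\ge0}\ \text{ has the law of }\ (|V(0)+W(t)|)_{t\ge0}.\tag{3.2}$$
Doob's inequality gives $\mathbb E\sup_t|W_i(t)|^2\le4d\sigma T$. Thus $\sup_t\big||V(t)|-|V(0)|\big|=o(\sqrt N)$ in probability.

Call $i$ *loud* if $\sup_t|W_i(t)|>\sigma^{1/4}$. The event
$$\Omega_N=\Big\{\sup_t|V(t)|^2\le(A+1)N,\ \text{and at most }\sigma^{1/4}N\text{ particles are loud}\Big\}$$
holds w.h.p. For a particle that is not loud, $(x_i-tv_i,v_i)$ changes by $O(\sigma^{1/4})$ between collisions.

Given the kicks, the map $Z(0)\mapsto Z(s)$ preserves Lebesgue measure, and the whole trajectory is a function of $Z(s)$. Let $\mathsf M$ be the probability measure $e^{-\pi|v|^2}dx\,dv$. For every event $\mathcal B$ and every $s$, it follows that
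$$\mathbb P(\mathcal B\cap\Omega_N\mid W)\le e^{C_1N}\,\mathsf M^{\otimes N}\{Z(s):\mathcal B\cap\Omega_N\text{ occurs}\},\tag{3.3}$$
where $C_1=A+\pi(A+1)$.

### 3.2. Lemmas that count collisions

Start a clock at time $s$. The *clusters* at time $r$ are the components of the graph of collisions that occurred in $(s,r)$. A collision between two different clusters is a *merger*. In particular, the first collision of any particle is a merger. We record a merger as $(r,i,j,\omega)$, with $i<j$.

A *weight* is a function $w(r,i,j,\omega)\ge0$ that may also depend on the velocities up to time $r$ and on the times and labels of earlier collisions. Set
$$\Lambda_w=\varepsilon^{d-1}\sum_{i<j}\int_s^T\!\!\int w(r,i,j,\omega)\,((v_i(r)-v_j(r))\cdot\omega)_+\,d\omega\,dr.$$

**Lemma 3.1.** *Consider any number of spheres. Fix their velocities at time $s$ and their kicks, and let $X$ denote their positions at time $s$. For every weight, every $n\ge 0$ and every $\Lambda>0$,*
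$$\int\mathbf 1\{\text{there are at least }n\text{ mergers},\ \Lambda_w\le\Lambda\}\prod_{l=1}^nw(r_l,i_l,j_l,\omega_l)\,dX\le\frac{\Lambda^n}{n!},$$
*where the product is over the first $n$ mergers.*

**Lemma 3.2.** *There is a nondecreasing function $m$ with $m(0+)=0$ such that, for fixed $s$ and $\eta>0$, each of the following numbers is w.h.p. at most $m(\eta)N$:*

*(a) the number of particles that collide in $(s,s+\eta]$;*

*(b) the number of particles whose first collision after $s$, at time $r$ say, is with a partner that collided during $(s,r)\cap[r-\eta,r)$;*

*(c) the number of collisions that are the first after $s$ for both partners, and that either have $B\le\eta$ or are followed within time $\eta$ by another collision of one of the partners.*

*The same holds with time running backwards from $s$.*

**Proof of Lemma 3.1.** Let $h_n$ list the first $n$ mergers. In each resulting cluster, call the member with the smallest label its root. Let $Y_n$ list the positions of the roots at time $s$.

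Between mergers each cluster moves as if it were alone, and its motion commutes with translations. By induction, $h_n$ determines the starting position of every particle relative to its root. Thus $(h_n,Y_n)$ determines $X$. Moreover, $h_n$ alone determines all velocities and collisions until the next merger.

Fix $h_{n-1}$, and let each cluster move alone for as long as that motion is defined. Two particles $i,j$ in different clusters have positions $y+q_i(r)$ and $y'+q_j(r)$, where $y,y'$ are entries of $Y_{n-1}$. The merger $(r,i,j,\omega)$ forces
$$y'-y=q_i(r)-q_j(r)+\varepsilon\omega.$$
The right side is Lipschitz in $(r,\omega)$, with Jacobian $\varepsilon^{d-1}|(v_i-v_j)\cdot\omega|$. Apply the area formula to whichever of $y,y'$ ceases to belong to a root. By induction, the image of Lebesgue measure under $X\mapsto(h_n,Y_n)$ is at most
$$dY_n\prod_{l=1}^n\varepsilon^{d-1}\big((v_{i_l}-v_{j_l})(r_l-)\cdot\omega_l\big)_+\,dr_l\,d\omega_l,\tag{3.4}$$
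with counting measure on the labels.

The integral over $Y_n$ equals one. Given $h_{l-1}$, let $\lambda(r)$ be the integral defining $\Lambda_w$, stopped at time $r$. Multiply the $l$th factor of (3.4) by $w$, sum over the labels and integrate in $\omega_l$. The result is at most $d\lambda(r_l)$. The variables $\lambda_l=\lambda(r_l)$ satisfy $0\le\lambda_1\le\dots\le\lambda_n\le\Lambda$. Integrating from $l=n$ down to $l=1$ gives at most $\Lambda^n/n!$. $\square$

**Proof of Lemma 3.2.** We may assume that $\eta$ is small. Let $D$ be a weight with values in $\{0,1\}$, and let $n_D$ count the mergers with $D=1$. On $\Omega_N$ we have $\Lambda_1\le CN$. For $\delta\in(0,1)$, apply Lemma 3.1 to $w=1+D/\delta$ and sum over $n$:
$$\int\delta^{-n_D}\mathbf 1\{\Omega_N,\ \Lambda_D\le\delta N\}\,dX\le e^{CN}.$$
By (3.3) and Chebyshev's inequality, w.h.p.
$$\Lambda_D\le\delta N\quad\Longrightarrow\quad n_D\le\frac{CN}{\log(1/\delta)}.\tag{3.5}$$
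For $D=\mathbf 1\{r\le s+\eta\}$ we have $\Lambda_D\le C\eta N$. This proves (a) with the bound $m_0(\eta)=C/\log(1/\eta)$.

Call a particle *agitated* at time $r$ if it collided during $(s,r)\cap[r-\eta,r)$. Apply (a) on a grid of mesh $\eta$. W.h.p. at most $2m_0(\eta)N$ particles are agitated at any one time.

Now let $D$ indicate that $i$ or $j$ is agitated, or that $B\le\eta$. The energy bound and the Cauchy–Schwarz inequality give
$$\Lambda_D\le C\big(\sqrt{m_0(\eta)}+\eta\big)N.$$
By (3.5), $n_D/N$ is w.h.p. bounded by a quantity that vanishes with $\eta$. This proves (b), and deals with the collisions in (c) that have $B\le\eta$.

The pairs in (c) are disjoint. We may discard those that contain a loud particle, or a particle of speed greater than $\eta^{-1/2}$ at time $s$, since there are at most $C\eta N$ of them. Consider a remaining pair with $B>\eta$.

After its collision, and until a third particle intervenes, $(x_j-x_i)\cdot\omega$ increases at rate at least $\eta-4\sigma^{1/4}>0$. The relative displacement in time $\eta$ is at most $3\sqrt\eta$, so the pair cannot meet again by going round the torus. Any next collision within time $\eta$ is therefore with a third particle. It is a merger with $D=1$, and each merger arises in this way from at most two pairs. This proves (c).

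Given the kicks, the reversed trajectory is a trajectory of the same kind, and (3.3) applies to it. The proof is thus valid backwards. $\square$

### 3.3. Lemmas on sums over pairs

Fix a time $s$, and write $z_i=z_i(s)$. For a deterministic kernel $k=k_N$ and a set $J$ of labels, put
$$g_J(z)=\frac1N\sum_{j\in J}k(z,z_j),\qquad\|k\|_\square=\sup_{|a|,|b|\le1}\Big|\iint k(z,z')a(z)b(z')\,dz\,dz'\Big|.$$
Let $\mathcal Z_R=\{z:|v|\le R\}$.

**Lemma 3.3.** *Suppose that $\int|k(z,z')|\,dz\le\Lambda$ for all $z'$ and $N$.*

*(a) For $L\ge2$, w.h.p. every $J$ satisfies*
$$\#\{i:|g_{J\setminus i}(z_i)|>2L\Lambda\}\le CN/\log L.$$

*(b) For each $\beta>0$ there is $\gamma=\gamma(\beta,\Lambda)>0$ with the following property. If $k$ is supported in $\mathcal Z_R^2$, $\sup|k|=o(N)$ and $\limsup\|k\|_\square\le\gamma$, then w.h.p. every $J$ satisfies*
$$\#\{i:|g_{J\setminus i}(z_i)|>\beta\}\le\beta N.$$

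**Proof.** Suppose that to every set $S$ of labels we attach a set $A_S\subset\mathcal Z$ of volume at most $\delta$, depending only on $(z_j)_{j\in S}$. If $S'$ is disjoint from $S$, the $\mathsf M^{\otimes N}$-probability that $z_i\in A_S$ for all $i\in S'$ is at most $\delta^{|S'|}$. There are $3^N$ pairs $(S,S')$. By (3.3), w.h.p.
$$\max_S\#\{i\notin S:z_i\in A_S\}\le\frac{CN}{\log(1/\delta)}.\tag{3.6}$$

Let $S$ be a uniformly chosen subset of $J$. If $|g_{J\setminus i}(z_i)|>2c$, then with probability at least $1/4$ we have both $i\notin S$ and $|g_S(z_i)|>c$. Some choice of $S$ therefore captures a quarter of all such $i$. Apply (3.6) to $A_S=\{|g_S|>c\}$, replaced by the empty set when its volume exceeds $\delta$. We find that, w.h.p.,
$$\max_S\|g_S\|_1\le c\delta\quad\Longrightarrow\quad\max_J\#\{i:|g_{J\setminus i}(z_i)|>2c\}\le\frac{CN}{\log(1/\delta)}.\tag{3.7}$$
Since $\|g_S\|_1\le\Lambda$, part (a) follows with $c=L\Lambda$ and $\delta=1/L$.

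For (b), split any $S$ at random into $S_1$ and $S_2$. The mean of $\|g_{S_1}-g_{S_2}\|_2^2$ is at most $\Lambda\sup|k|/N$. Hence some splitting has $\|g_{S_1}-g_{S_2}\|_1=o(1)$, uniformly in $S$. Put
$$h(z')=\int\operatorname{sgn}(g_{S_1}(z))\,k(z,z')\,dz.$$
This function depends only on the particles in $S_1$. It satisfies $|h|\le\Lambda$ and, for large $N$, $\|h\|_1\le2\gamma$. Apply (3.6) with $A_{S_1}=\{|h|>2\sqrt\gamma\}$. W.h.p., for every $S$,
$$\|g_S\|_1\le\frac2N\sum_{j\in S_2}h(z_j)+o(1)\le5\sqrt\gamma+\frac{C\Lambda}{\log(1/\gamma)}.$$
For small $\gamma$, (3.7) with $c=\beta/2$ gives (b). $\square$

Divide $\mathcal Z$ into cubes of side $\ell=1/\lceil N^{1/(4d)}\rceil$. Call a particle *$K$-regular* at time $s$ if its speed is at most $K$ and its cube contains at most $KN\ell^{2d}$ other particles.

**Lemma 3.4.** *For $K\ge4$, w.h.p. all but $CN/\log K$ particles are $K$-regular. Every weak limit of their empirical measure, normalized by $N$, has density at most $K$.*

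**Proof.** Apply Lemma 3.3(a) to $\ell^{-2d}$ times the indicator that $z$ and $z'$ lie in the same cube, and use the energy bound. The regular particles give each cube mass at most $K\ell^{2d}+1/N=(K+o(1))\ell^{2d}$. $\square$

### 3.4. Bounds on the meeting probability

Fix a continuous function $\phi(r,x,v,v_*,\omega)\ge0$ of compact support, with $B\ge\kappa>0$ on its support. Fix $R\ge1$, a time $p$, and numbers $0<\eta<\tau\le1/(10R)$.

For $z_i=z_i(p)\in\mathcal Z_R$, the *free path* of $i$ is given by
$$\bar v_i(r)=v_i+w_i(r),\qquad\bar x_i(r)=x_i+(r-p)v_i+\Xi_i(r),$$
where $w_i=W_i-W_i(p)$ and $\Xi_i(r)=\int_p^rw_i$. It is *quiet* if $|w_i|\le2\sigma^{1/4}$ on $[p,p+\tau]$. A *meeting* of $i$ and $j$ is a time at which $\bar x_j-\bar x_i=\varepsilon\omega$ and $(\bar v_i-\bar v_j)\cdot\omega>0$. Define
$$e_{ij}=\mathbf 1\{\text{both paths are quiet}\}\sum_{\text{meetings }r\in(p+\eta,\,p+\tau]}\phi(r,\bar x_i,\bar v_i,\bar v_j,\omega),$$
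and
$$k(z_i,z_j)=N\,\mathbb E(e_{ij}\mid\mathcal F_p).$$
These formulas define $k$ on all of $\mathcal Z_R^2$, and we set $k=0$ elsewhere.

Suppose that a meeting contributes to $e_{ij}$. For large $N$, the function $(\bar x_j-\bar x_i)\cdot\omega$ is then strictly decreasing throughout the window, and the relative displacement is less than $1/3$. So the free paths are more than $\varepsilon$ apart at all earlier times in the window. In particular, at most one meeting contributes.

For $a,b$ supported in $\mathcal Z_R$, let
$$\mathcal T_\eta(a,b)=\int_{p+\eta}^{p+\tau}\!\!\int\phi B\;a(x-(r-p)v,v)\,b(x-(r-p)v_*,v_*)\,dx\,dv\,dv_*\,d\omega\,dr.$$
Then
$$|\mathcal T_\eta(a,b)|\le C\tau\min\{\|a\|_1\|b\|_\infty,\ \|a\|_\infty\|b\|_1\}.\tag{3.8}$$
Let $P$ denote averaging over the cells that a cubic grid cuts out of $\mathcal Z_R$. Let $\bar k$ be the kernel of the form $\mathcal T_\eta(P\cdot,P\cdot)$. It is nonnegative and piecewise constant. By (3.8), its integral in either variable is at most $C\tau$.

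**Lemma 3.5.** *Assume (1.6).*

*(a) There is a symmetric kernel $\hat k\ge k$, supported in $\mathcal Z_R^2$, with $\int\hat k(z,z')\,dz\le C\tau$, such that for large $N$ and $l\in\{i,j\}$,*
$$\mathbb E\big[\mathbb E(e_{ij}\mid\mathcal F_p,w_l)^2\,\big|\,\mathcal F_p\big]^{1/2}\le\hat k(z_i,z_j)/N.$$
*The constant $C$ depends on $\phi$ and $R$, but not on $\tau$ or $\eta$.*

*(b) We have $\sup k=o(N)$.*

*(c) As the mesh of the grid tends to zero, $\limsup_N\|k-\bar k\|_\square\to0$.*

**Proof.** We shift time so that $p=0$. Let $G_\varsigma$ be the periodized Gaussian density with covariance $\varsigma\,\mathrm{Id}$. The vector $\Xi_i(r)$ has covariance $\varsigma(r)\mathrm{Id}$. Since $\theta\to0$, we have $c_\eta\sigma\le\varsigma(r)\le C\sigma$ for $r\in[\eta,\tau]$.

(a) Between kicks, the free path of $j$ is a straight line whose position and velocity have a joint density. Apply the area formula on each such interval, with the path of $i$ fixed. As $\phi B$ is bounded, we obtain
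$$\mathbb E(e_{ij}\mid\mathcal F_p,w_i)\le C\varepsilon^{d-1}\int_\eta^\tau\!\!\int G_{\varsigma(r)}\big(x_i-x_j+r(v_i-v_j)+\varepsilon\omega+\Xi_i(r)\big)\,d\omega\,dr.$$
A Gaussian integral, with Minkowski's inequality over lattice translates, gives
$$\big(\mathbb E\,G_{\varsigma(r)}(y+\Xi_i(r))^2\big)^{1/2}\le CG_{3\varsigma(r)}(y).$$
The same argument applies with $i$ and $j$ exchanged. We may therefore take, on $\mathcal Z_R^2$,
$$\hat k(z_i,z_j)=C\int_\eta^\tau\!\!\int G_{3\varsigma(r)}\big(x_i-x_j+r(v_i-v_j)+\varepsilon\omega\big)\,d\omega\,dr.\tag{3.9}$$
Integration in $z_i$ gives at most $C\tau$.

(b) The kernel $k$ vanishes unless $|v_i-v_j|\ge\kappa/2$. In that case (3.9) integrates a Gaussian of width comparable to $\sqrt\sigma$ along a bounded segment, traversed at speed at least $\kappa/2$. Hence
$$k\le C_\eta\,\sigma^{-(d-1)/2}=o(\varepsilon^{-(d-1)})=o(N).$$
This is the only use of the condition $\sigma/\varepsilon^2\to\infty$.

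(c) Let $|a|,|b|\le1$ be supported in $\mathcal Z_R$. Fix the kicks and apply the area formula to the initial positions. This shows that $\iint k\,a\otimes b$ is the expectation, on the event that both paths are quiet, of
$$\int(\phi B)(r,x,v+w_i,v_*+w_j,\omega)\;a(x-\Xi_i-rv,v)\;b(x+\varepsilon\omega-\Xi_j-rv_*,v_*),$$
integrated over $r\in[\eta,\tau]$ and $x,v,v_*,\omega$. By uniform continuity, we may remove $w_i$ and $w_j$ from $\phi B$ at a cost $o(1)$. By the Stone–Weierstrass theorem, it suffices to treat a product $\Phi(r,x,\omega)\psi(v)\psi_*(v_*)$ in place of $\phi B$.

The integral then depends on $a$ only through a spatial translate of
$$\rho_a(r,x)=\int a(x-rv,v)\psi(v)\,dv,$$
and similarly for $b$. For $\xi\in\mathbb Z^d\setminus\{0\}$, use Plancherel's theorem in the component of $v$ along $\xi$ and the Cauchy–Schwarz inequality in the other components:
$$\int_{\mathbb R}|\hat\rho_a(r,\xi)|^2dr\le\frac C{|\xi|}\int|\hat a(\xi,v)|^2dv.\tag{3.10}$$
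Translating $\rho_a(r,\cdot)$ by an $r$-dependent vector of length at most $h$ therefore changes $\rho_a$ by $O(\sqrt h)$ in $L^2$. It follows that $\iint k\,a\otimes b\to\mathcal T_\eta(a,b)$, uniformly in $a$ and $b$.

The map $a\mapsto\rho_a$ is Hilbert–Schmidt on each Fourier mode. By (3.10), it is compact from $L^2(\mathcal Z_R)$ to $L^2([0,\tau]\times\mathbb T^d)$. The operators $P$ are self-adjoint and converge strongly to the identity. Thus $\|\rho_{a-Pa}\|_2\to0$ uniformly in $a$, which proves (c). $\square$

### 3.5. Assembling the estimates

A *family at time $s$*, where $s$ is dyadic, is an $\mathcal F_s$-measurable set $I$ of labels, given for each $N$. Its *survivors* $I_r$ are the members that do not collide in $(s,r]$. For two families $I,J$ at time $s$, put
$$a^N_r=\frac1N\sum_{i\in I_r}\delta_{z_i(r)},\qquad b^N_r=\frac1N\sum_{j\in J_r}\delta_{z_j(r)},\qquad\Gamma^N_{I,J}=\frac1N\sum\delta_{(r,x_i,v_i,v_j,\omega)}.$$
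The last sum is over ordered pairs $(i,j)\in I\times J$ whose first collisions after $s$ are with each other. It records the incoming velocities.

These measures have mass at most one, and they are tight by the definition of $\Omega_N$. By a *limit* we mean a joint subsequential limit in law of countably many such measures, and we indicate it by dropping the superscript $N$. More measures can be included by passing to a further subsequence.

By Lemma 3.4, $a_r$ has a density for each dyadic $r$. The function $r\mapsto a_r^\sharp$ is nonincreasing, and Lemma 3.2(a) gives
$$\|a_r^\sharp-a_{r'}^\sharp\|_1\le m(|r-r'|).\tag{3.11}$$
We extend $a_r$ and $b_r$ to all $r\in[s,T]$ by continuity.

**Proposition 3.6 (Stosszahlansatz).** *Assume (1.6). In every limit, almost surely,*
$$\Gamma_{I,J}=\mathbf 1\{r>s\}\,a_r(x,v)\,b_r(x,v_*)\,B\;dr\,dx\,dv\,dv_*\,d\omega.$$

**Proof. Step 1: reductions.** Removing the particles that are not $K$-regular at time $s$ reduces the mass of each measure by at most $C/\log K$. By monotone convergence as $K\to\infty$, we may assume that all members of $I$ and $J$ are $K$-regular. Then $a_r$ and $b_r$ are bounded by $K$ and supported in $\mathcal Z_K$.

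By Lemma 3.2(a) and (c), the measure $\Gamma=\Gamma_{I,J}$ charges neither a single time nor the set $\{B=0\}$. It suffices to identify $\Gamma(\phi)$ for $\phi$ as in Section 3.4. Take $R=K+1$. Constants may now depend on $K$ and $\phi$.

Divide $(s,T]$ into windows of small dyadic length $\tau$, and consider one window $\Delta=(p,p+\tau]$. Given $\eta$ and a large $L$, define the $\mathcal F_p$-measurable set
$$\mathcal G=\Big\{i:z_i(p)\in\mathcal Z_R,\ \frac1N\sum_{j\ne i}\hat k(z_i(p),z_j(p))\le L\tau\Big\}.$$
Put $I'=I_p\cap\mathcal G$ and $J'=J_p\cap\mathcal G$, and let $a',b'$ be their limit densities at time $p$. Lemma 3.3(a) gives
$$\|a_p-a'\|_1+\|b_p-b'\|_1\le C/\log L.\tag{3.12}$$

**Step 2: counting the meetings.** Let
$$U^N=\frac1N\sum_{i\in I',\,j\in J',\,i\ne j}e_{ij}.$$
Given $\mathcal F_p$, terms with disjoint labels are independent. Lemma 3.5(a) and the definition of $\mathcal G$ therefore give
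$$\operatorname{Var}(U^N\mid\mathcal F_p)\le\frac CN\big(L\tau+(L\tau)^2\big).$$
The conditional mean of $U^N$ is $N^{-2}\sum k(z_i,z_j)$, summed over the same pairs.

Apply Lemma 3.3(b) to $k-\bar k$, as parts (b) and (c) of Lemma 3.5 allow. For any $\beta>0$ and any sufficiently fine grid, w.h.p.
$$\Big|\frac1N\sum_{j\in J'\setminus i}(k-\bar k)(z_i,z_j)\Big|\le\beta$$
for all but $\beta N$ labels $i$. For the exceptional $i\in I'$, the left side is w.h.p. at most $L\tau+C\tau$, because $i\in\mathcal G$ and $b'\le K$.

The sum $N^{-2}\sum\bar k(z_i,z_j)$ converges to $\mathcal T_\eta(Pa',Pb')$. Letting $\beta$ and the mesh tend to zero, we conclude that the limit of $U^N$ is $\mathcal T_\eta(a',b')$.

**Step 3: the upper bound.** Every collision recorded by $\Gamma^N$ in $\Delta$ is a meeting of free paths. It is counted in $U^N$ unless it occurs by time $p+\eta$, or involves a particle that is loud or lies outside $\mathcal G$. Each particle takes part in at most one recorded collision. Hence
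$$\Gamma(\phi\mathbf 1_\Delta)\le\mathcal T_\eta(a',b')+Cm(\eta)+C/\log L.$$
Letting $\eta\to0$ and $L\to\infty$ gives
$$\Gamma(\phi\mathbf 1_\Delta)\le\mathcal T_0(a_p,b_p).\tag{3.13}$$

**Step 4: third particles.** Let $H_i$ be the event that $i$ collides during $\Delta$, and put $\alpha_i=\mathbb P(H_i\mid\mathcal F_p)$. Let $H_i^j$ be the corresponding event in the system obtained by deleting $j$ at time $p$ and keeping all other kicks. The two systems agree until $j$ collides, so
$$H_i^j\subset H_i\cup H_j.$$

Suppose that $e_{ij}>0$, but that the meeting is not recorded as a collision. Then $i$ or $j$ collides earlier in $\Delta$. The earliest such collision is with a third particle, since the two free paths are apart before their meeting. Therefore $H_i^j$ or $H_j^i$ occurs.

The event $H_i^j$ does not depend on $w_j$. Integrate in $w_j$ first, and then use the Cauchy–Schwarz inequality and Lemma 3.5(a):
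$$\mathbb E(e_{ij}\mathbf 1_{H_i^j}\mid\mathcal F_p)\le\frac{\hat k(z_i,z_j)}N\sqrt{\alpha_i+\alpha_j}.$$
The same bound holds for $H_j^i$. Summing over $i,j\in\mathcal G$, we obtain
$$\mathbb E\big(U^N-\Gamma^N(\phi\mathbf 1_\Delta)\big)_+\le4L\tau\,\mathbb E\,\frac1N\sum_i\sqrt{\alpha_i}\le4L\tau\sqrt{m(\tau)}+o(1).$$
The last inequality uses Jensen's inequality and Lemma 3.2(a). Pass to the limit, use (3.8) and (3.12), and let $\eta\to0$. Together with (3.13), this yields
$$\mathbb E\big|\mathcal T_0(a_p,b_p)-\Gamma(\phi\mathbf 1_\Delta)\big|\le C\tau\Big(L\sqrt{m(\tau)}+\frac1{\log L}\Big).$$

Now sum over the windows. By (3.11), the sum of the terms $\mathcal T_0(a_p,b_p)$ differs from $\int\phi\,a_rb_rB$ by at most $Cm(\tau)$. Let $\tau\to0$ and then $L\to\infty$. $\square$

## 4. The macroscopic densities, and first and last collisions

This section supplies the compactness in Theorem 1.1. It also shows that Proposition 3.6 covers the collisions needed to derive (1.4).

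**Lemma 4.1.** *The sequence $\{\mathcal P_N\}$ is tight. Every limit has the form $f_t\,dz$, with $f\in C([0,T];L^1)$ and $\int f_t(1+|v|^2+|\log f_t|)\le C$.*

**Proof.** Apply Lemma 3.2(a) on a grid of mesh $\eta$. W.h.p., whenever $|t-t'|\le\eta$, the bounded Lipschitz distance between $\mu^N_t$ and $\mu^N_{t'}$ is at most $C(m(\eta)+\eta+\sigma^{1/4})$. With the energy bound, this gives tightness and the weak continuity of limit paths. Absolute continuity and continuity in $L^1$ follow from Lemma 3.4 and from the bound $\|f_t^\sharp-f_s^\sharp\|_1\le2m(|t-s|)$ at dyadic times.

For bounded continuous $\varphi$, (3.3) and Chebyshev's inequality show that, w.h.p.,
$$\int\varphi\,d\mu^N_t\le\log\int e^\varphi\,d\mathsf M+C_1+1.$$
Take countably many $\varphi$ and $t$, and use lower semicontinuity. The entropy of $f_t$ relative to $\mathsf M$ is then at most $C_1+1$ for all $t$. The energy bound completes the proof. $\square$

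An *$n$-window* is an interval $(l2^{-n},(l+1)2^{-n}]$. Call a collision *$n$-clean* if, for both partners, it is their first collision in its $n$-window.

**Lemma 4.2.** *Let $s<t$ be dyadic. There are numbers $\delta_n\to0$ such that, for each large $n$, w.h.p. the following holds. For all but $\delta_nN$ of the particles that collide in $(s,t]$, both the first and the last collision in this interval are $n$-clean.*

**Proof.** The assertion for first collisions is Lemma 3.2(b) with $\eta=2^{-n}$.

For last collisions, choose $n_0$ such that $s$ and $t$ are multiples of $2^{-n_0}$. Apply Lemma 3.2(b) backwards from $t$. For all but $m(2^{-n_0})N$ particles, the last collision is also the partner's last collision in that $n_0$-window.

Next apply Lemma 3.2(c) backwards from the right endpoint of every $n_0$-window, with $\eta=2^{-n}$. For all but $2^{n_0}Tm(2^{-n})N$ of these collisions, neither partner collided during the preceding time $2^{-n}$. Such collisions are $n$-clean. The exceptional fraction of particles is at most
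$$m(2^{-n_0})+2^{n_0+1}Tm(2^{-n}).$$
This tends to zero if $n_0$ increases slowly enough with $n$. $\square$

## 5. Deriving the Boltzmann equation

We now prove Theorem 1.1. Take a joint limit of $\mu^N$ and of the countably many measures introduced below. Write $\nu=\nu[f]$. Since $\nu$ is locally integrable, $\int_0^T\nu_r^\sharp\,dr<\infty$ for almost every $z$. Put
$$E(s,t)=\exp\Big(-\int_s^t\nu_r^\sharp\,dr\Big).$$

For $r$ in an $n$-window $(p,q]$, let $f_r^{(n)}$ be the density of the survivors of the family of all particles at time $p$. Then
$$f^{(n)}_r\le f_r^{(n+1)}\le f_r,\qquad\|f_r-f_r^{(n)}\|_1\le m(2^{-n}).$$
Let $\Gamma^{(n)}$ be the limit measure of the $n$-clean collisions, each recorded in both orders. By Proposition 3.6, its density satisfies
$$f^{(n)}_r(x,v)f^{(n)}_r(x,v_*)B\ \uparrow\ f_r(x,v)f_r(x,v_*)B.\tag{5.1}$$

**Step 1: the loss term.** Let $I$ be a family at time $s$, with survivor densities $a_r$, and let $t>s$ be dyadic. In each $n$-window $(p,q]\subset(s,t]$, apply Proposition 3.6 to $I_p$ and the family of all particles. Together, these measures record exactly those members of $I$ whose first collision after $s$ occurs by time $t$ and is $n$-clean.

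Push the measures forward by $(x-rv,v)$. Lemma 4.2 gives
$$\Big\|a_s^\sharp-a_t^\sharp-\int_s^t\big(a\,\nu[f^{(n)}]\big)_r^\sharp\,dr\Big\|_1\le\delta_n.$$
By monotone convergence, $a_s^\sharp-a_t^\sharp=\int_s^ta_r^\sharp\nu_r^\sharp\,dr$. This extends to all $t$ by continuity. Solving the equation for almost every $z$, we find
$$a_t^\sharp=a_s^\sharp\,E(s,t).\tag{5.2}$$

**Step 2: particles that have just collided.** Let $\hat\Gamma^{(n)}$ be the limit measure of those ordered $n$-clean collisions after which the first particle does not collide again in the same $n$-window. By (5.1), it has density $\chi_nf_r(x,v)f_r(x,v_*)B$, with $0\le\chi_n\le1$.

For $n\ge n_0$, every $n_0$-clean collision is $n$-clean. Apply Lemma 3.2(c) from the left endpoint of each $n_0$-window. It shows that $(\Gamma^{(n_0)}-\hat\Gamma^{(n)})_+$ has mass at most $2^{n_0+1}Tm(2^{-n})$. In view of (5.1), along a subsequence of $n$,
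$$\chi_n\to1\quad\text{almost everywhere on }\{f_r(x,v)f_r(x,v_*)B>0\}.\tag{5.3}$$

For an $n$-window $\Delta=(p,q]$, let $I^\Delta$ consist of the particles that have exactly one collision in $\Delta$, that collision being $n$-clean. This is a family at time $q$. Let $c_\Delta$ be its limit density at that time, in the coordinates $(x-qv,v)$. Then $c_\Delta$ is the image of $\mathbf 1_\Delta\hat\Gamma^{(n)}$ under $(x-rv',v')$.

The involution $(v,v_*,\omega)\mapsto(v',v_*',-\omega)$ preserves $B\,dv\,dv_*d\omega$. Hence $c_\Delta=\int_\Delta(Q_n)^\sharp_r\,dr$, where
$$Q_n(r,x,v)=\iint\chi_n(r,x,v',v_*',-\omega)\,f_r(x,v')f_r(x,v_*')\,B\,dv_*d\omega.$$
We have $Q_n\le Q^+(f,f)$. By (5.3) and Fatou's lemma, $Q_n\to Q^+(f,f)$ almost everywhere.

**Step 3: the gain term.** Let $t$ be dyadic, and classify the particles by their last collision before $t$. By (5.2), those with no collision have density $f_0E(0,t)$. Those whose last collision is $n$-clean and lies in $\Delta$ are exactly the survivors of $I^\Delta$. Their density is $c_\Delta E(q,t)$. By Lemma 4.2, the remaining particles have mass at most $\delta_n$.

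Writing $q_n(r)$ for the right endpoint of the $n$-window containing $r$, we obtain
$$\Big\|f_t^\sharp-f_0E(0,t)-\int_0^t(Q_n)_r^\sharp\,E(q_n(r),t)\,dr\Big\|_1\le\delta_n.$$
Pass to a subsequence along which this difference tends to zero almost everywhere. Since $E(0,t)>0$, Fatou's lemma shows that $\int_0^tQ^+(f,f)_r^\sharp\,dr<\infty$ for almost every $z$. Dominated convergence now gives
$$f_t^\sharp=f_0E(0,t)+\int_0^tQ^+(f,f)_r^\sharp\,E(r,t)\,dr.\tag{5.4}$$

For almost every $z$, the right side is absolutely continuous in $t$. The left side is continuous in $L^1$, so (5.4) holds for every $t\le T$. Differentiating gives (1.4). As $T$ is arbitrary, this and Lemma 4.1 prove Theorem 1.1. $\square$

## 6. Uniqueness, and the threshold for the noise

**Proof of Corollary 1.2.** Write $\langle v\rangle^2=1+|v|^2$. The moment bound makes both collision terms of $g$ integrable against $\langle v\rangle^2$, so $g$ conserves mass and energy. Any limit $f$ has $f_0=g_0$. By (3.2) and lower semicontinuity,
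$$\int\langle v\rangle^2f_t\le\int\langle v\rangle^2g_0=\int\langle v\rangle^2g_t.$$
Put $h=(g-f)_+$ and $y(t)=\int\langle v\rangle^2h_t$. Then
$$\int\langle v\rangle^2(f_t-g_t)_+\le y(t).\tag{6.1}$$

Along almost every characteristic,
$$(\partial_t+v\cdot\nabla_x)h\le Q^+(h,g)+Q^+(g,h)-h\,\nu[g]+g\,\nu[(f-g)_+].$$
Here we used $f\ge g-h\ge0$ in the gain term, and $f\le g$ on $\{h>0\}$ in the loss term.

Multiply by $\langle v\rangle^2$ and integrate. All terms are finite, since $h\le g$. By conservation of energy in a collision, the first three terms add up to
$$\int h(x,v)\,g(x,v_*)\,\langle v_*\rangle^2B\le Cy(t).$$
The last term contributes at most $Cy(t)$, by (6.1). Gronwall's inequality gives $y=0$, and (6.1) then gives $f=g$. The limit is deterministic and continuous, so the convergence is uniform in probability. $\square$

**Proof of Theorem 1.3. Step 1: the initial law.** Fix a small $t_0\in(0,1)$. Let $F_N$ be uniform on the configurations in which all speeds are at most one and the lines $x_i+rv_i$ stay more than $3\varepsilon$ apart for $0\le r\le t_0$.

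Given fewer than $N$ such lines, the positions forbidden to a further line have volume at most
$$CN(\varepsilon^{d-1}t_0+\varepsilon^d)\le1/2.$$
It follows that each $n$-particle marginal of $F_N$ is at most $2^n$ times the uniform law on $\mathcal Z_1^n$. In particular (1.5) and (3.1) hold, and Lemma 4.1 applies.

**Step 2: collisions are rare.** Let $t\le t_0$. Call $i$ *displaced* if $\sup_{r\le t}|\int_0^rW_i|>\varepsilon$. By Doob's inequality, this has probability at most $C\sigma t^3/\varepsilon^2\le Ct^3$. Every cluster of size at least two at time $t$ contains a displaced particle, as one sees from its first collision.

For a set $S$ of $n$ labels, let those spheres evolve alone with their own kicks. Use (3.2), and apply Doob's inequality to $\exp(\sum_{i\in S}|W_i|^2/4\sigma)$. The probability that $\sum_{i\in S}|v_i|^2$ exceeds $4n$ before time $t_0$ is at most $2^{dn/2}e^{-n/4\sigma}$, and it is zero if $\sigma=0$. Since $\sigma=O(\varepsilon^2)$, w.h.p. this happens for no set $S$.

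If $S$ is a cluster at time $t$, its isolated evolution has $n-1$ mergers. Under the preceding energy bound, $\Lambda_1\le Cn^2t_0/N$ on $[0,t_0]$. Lemma 3.1 holds for each choice of the kicks. On the event just described, the expected number of particles that collide by time $t$ is therefore at most
$$\sum_{n\ge2}n\binom Nn2^n\cdot Cnt^3\cdot\frac{(Cn^2t_0/N)^{n-1}}{(n-1)!}\le CNt^3,$$
provided that $t_0$ is small. Every limit thus satisfies $\mathbb E\|f_t^\sharp-f_0\|_1\le Ct^3$. By Fatou's lemma, almost surely,
$$\liminf_{t\downarrow0}t^{-1}\|f_t^\sharp-f_0\|_1=0.\tag{6.2}$$

**Step 3: comparison with (1.1).** Suppose that $f$ is a solution, so that (5.4) holds. Substitute $r=ut$ in (5.4), with $u\in[0,1]$. As $t\downarrow0$, we have $f_{ut}\to f_0$ in $L^1$ and $E(0,t)\to1$ almost everywhere. The integrand of the gain term therefore converges locally in measure. Fatou's lemma gives
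$$\liminf_{t\downarrow0}t^{-1}\|f_t^\sharp-f_0\|_1\ge\int_{\{f_0=0\}}Q^+(f_0,f_0)\,dz.\tag{6.3}$$

Take any $x$ for which $f_0(x,\cdot)\ne0$. The essential support of this function is compact. Choose $v$ in it with maximal norm, and choose $v_*$ in it that is not a multiple of $v$. The outgoing velocities in (1.3) fill the sphere with diameter $[v,v_*]$. This sphere contains a point of norm
$$\tfrac12\big(|v+v_*|+|v-v_*|\big)>|v|.$$
By continuity, a set of collisions of positive measure produces velocities outside the support. The right side of (6.3) is therefore positive, contradicting (6.2). $\square$
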